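\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[left=2.3cm,right=2.3cm,top=2cm,bottom=2.4cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Id}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\title{The spectral edge of arbitrary digraphs with Gaussian weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
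Let $X_n$ be an $n\times n$ matrix with independent centered complex Gaussian
entries, whose variances $S_{ij}$ are arbitrary with sum $O(n)$. We determine
exactly the outer radius of the limiting spectrum of $X_n$. It equals
$e^{\Lambda/2}$, where $\Lambda$ is the free energy of a directed polymer on the
digraph $S$ with independent exponential vertex weights. The digraph need not be
tree-like, expanding or of large degree.

The formula shows that the square-root law for the spectral edge depends on the
geometry. The edge is $\sqrt d$ on locally tree-like $d$-regular expanders. On the
oriented lattice of dimension $1+m$ and degree $d=2m$, it is $\sqrt d$ if and only
if $m\ge3$.

The proof does not use Hermitization. It rests on an exact change of measure, valid
for every $n$ and every $S$, which turns the squared moduli of a resolvent vector
into polymer partition functions.
\end{abstract}

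\maketitle

{\footnotesize
\tableofcontents
}

\section{Introduction}

\subsection{Context and main result}

Let $S=S_n$ be a deterministic $n\times n$ matrix with nonnegative entries, for
instance the adjacency matrix of a digraph. We study the random matrix $X=X_n$
given by
\[
 X_{ij}=\sqrt{S_{ij}}\,g_{ij},
\]
where the $g_{ij}$ are independent with density $\pi^{-1}e^{-|z|^2}$ on $\C$. Its
eigenvalues are labeled so that $|\lambda_1|\ge\dots\ge|\lambda_n|$, and
$\mu_X=\frac1n\sum_j\delta_{\lambda_j}$. Our only standing assumption is that, for
some constant $\kappa$,
\begin{equation}\label{eq:standing}
 \sum_{i,j}S_{ij}\le\kappa n .
\end{equation}
The size $n$ runs through any infinite set of integers, so all statements below
apply to subsequences.

Where does the bulk of the spectrum end? In the standard models the answer is a
square root. If all the variances are of order $1/n$, the edge is $\sqrt{\rho(S)}$,
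where $\rho$ denotes the spectral radius \cite{AEK18,AEK21}. For the unweighted
directed Erd\H{o}s--R\'enyi graph of mean degree $d>1$, Coste and Zhu \cite{CZ}
recently proved that it is $\sqrt d$. The first result uses a mean-field equation
for the resolvent, and the second a recursion on a tree. Neither tool is available
on a general sparse digraph, not even on the square lattice. We give a formula for
the edge that holds for every sequence $S_n$.

For a nonnegative matrix $f$, put $f_i=\sum_jf_{ij}$ and $|f|=\sum_if_i$. We call
$f$ a \emph{flow} if $f_i=\sum_jf_{ji}$ for all $i$. Given another nonnegative
matrix $W$, set
\[
 \Phi_W(f)=\sum_{i,j:\,f_{ij}>0}f_{ij}\log\frac{W_{ij}f_i}{f_{ij}}\in[-\infty,\infty).
\]
This function of $f$ is concave and homogeneous of degree one. A flow with $|f|=1$
is the law of one step of a stationary Markov chain, and $\Phi_W(f)$ is the mean
log-weight of a step plus the entropy rate. The classical variational principle for
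the Perron root (see \cite{DV} and \cite[Section~3.1]{DZ}) reads
\begin{equation}\label{eq:DV}
 \log\rho(W)=\max\{\Phi_W(f): f\text{ is a flow},\ |f|=1\}.
\end{equation}
To see a positive proportion of the eigenvalues, we keep only the flows that are
spread over a positive proportion of the vertices. For $K\ge1$, let
\[
 \Lambda_K(W)=\max\{\Phi_W(f): f\text{ is a flow},\ |f|=1,\ f_i\le K/n\text{ for all }i\}.
\]
Finally, let $\xi_1,\dots,\xi_n$ be independent exponential variables of mean one.
We write $\xi S$ for the matrix $(\xi_iS_{ij})$, and likewise with other vectors in
place of $\xi$. Define
\begin{equation}\label{eq:Lambda}
 \Lambda^-=\sup_{K\ge1}\liminf_{n\to\infty}\E\Lambda_K(\xi S),\qquad
 \Lambda^+=\sup_{K\ge1}\limsup_{n\to\infty}\E\Lambda_K(\xi S).
\end{equation}
These numbers lie in $[-\infty,\infty]$. They are the lower and upper bulk free
energies of the directed polymer on $S$ in the environment $\xi$.

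\begin{theorem}[Outer radius]\label{thm:main}
Assume \eqref{eq:standing}, and let $r>0$.
\begin{enumerate}
\item[(a)] If $r<e^{\Lambda^-/2}$, there is $c>0$ such that, with probability
tending to one, at least $cn$ eigenvalues of $X$ have modulus larger than $r$.
\item[(b)] If $r>e^{\Lambda^+/2}$, then $\mu_X(\{|z|>r\})\to0$ in probability.
\end{enumerate}
In particular, if $\mu_X$ converges weakly in probability to a deterministic measure
$\mu$, then
\begin{equation}\label{eq:outer}
 \sup\{|z|:z\in\supp\mu\}=e^{\Lambda^+/2}.
\end{equation}
\end{theorem}

We apply the formula in two settings. The first gives a bound of Alon--Boppana type
for every regular digraph. Here $\gamma=0.577\ldots$ is Euler's constant.

\begin{corollary}[Regular digraphs]\label{cor:regular}
Fix $d\ge1$, and let $S_n$ be the adjacency matrices of digraphs in which all
in-degrees and out-degrees equal $d$.
\begin{enumerate}
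\item[(i)] We always have $e^{\Lambda^-/2}\ge e^{-\gamma/2}\sqrt d$.
\item[(ii)] If there are $o(n)$ directed cycles of each fixed length, then
$e^{\Lambda^+/2}\le\sqrt d$.
\item[(iii)] If $d\ge2$, and the underlying undirected multigraphs converge locally
to a tree and have edge expansion bounded away from zero, then
$e^{\Lambda^\pm/2}=\sqrt d$.
\end{enumerate}
\end{corollary}

Long directed cycles attain the constant $e^{-\gamma/2}=0.749\ldots$ in (i).

The second setting is the oriented lattice $\Z\times\Z^m$, $m\ge1$, with the edges
$(t,y)\to(t+1,y\pm e_l)$ for $1\le l\le m$. Put independent exponential weights of
mean one on its vertices. Let $Z_k$ be the sum, over the $(2m)^k$ oriented paths of
length $k$ from the origin, of the product of the weights of their first $k$
vertices. By superadditivity, the limit
\[
 F_m=\lim_{k\to\infty}\frac1k\E\log Z_k\le\log(2m)
\]
exists. It is the usual free energy of the directed polymer in dimension $1+m$
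\cite{Comets}.

\begin{theorem}[Spectral edge on lattices]\label{thm:lattice}
Let $S$ be the adjacency matrix of the oriented torus $(\Z/L\Z)^{1+m}$, which has
$n=L^{1+m}$ vertices and degree $d=2m$. For every sequence of indices $j=o(n)$,
including $j=1$,
\[
 |\lambda_j|\xrightarrow[L\to\infty]{\Prob}e^{F_m/2}.
\]
The limit equals $\sqrt d$ if $m\ge3$, and is strictly smaller than $\sqrt d$ if
$m\le2$.
\end{theorem}

\paragraph{Scope of the results.}
Theorem~\ref{thm:main} locates the edge of the bulk. It does not assert that
$\mu_X$ converges, and in general it allows $o(n)$ outliers. The edge can be
infinite: linearly many disjoint short cycles with weights bounded below produce
arbitrarily large eigenvalues with positive density. The proof uses the Gaussian law
in an essential way. By conditioning on the graph, the theorem applies to
Erd\H{o}s--R\'enyi digraphs with Gaussian weights, but it does not contain the
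unweighted theorem of \cite{CZ}.

\subsection{Related work}

For variances of order at most $1/n$, the limiting spectrum was described by Cook,
Hachem, Najim and Renfrew \cite{CHNR} and by Alt, Erd\H{o}s and Kr\"uger
\cite{AEK18,AEK21}. Upper bounds of square-root type on the spectral radius are
known for much sparser profiles \cite{BBK,HL,Han}.

In bounded degree, the exact results that we know concern tree limits. Sah,
Sahasrabudhe and Sawhney \cite{SSS} proved that the spectrum of the directed
Erd\H{o}s--R\'enyi graph has a limit, whose outer radius was found in \cite{CZ}, in
agreement with the cavity prediction \cite{MNR}. Heiny and Louvaris \cite{HeL} use a
cavity recursion to find the outer radius for self-normalized heavy-tailed matrices.
He and Huang \cite{HH} proved the oriented Kesten--McKay law for random regular
digraphs, and McKenzie \cite{McK} proved an Alon--Boppana bound for non-backtracking
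matrices.

Polymers have appeared before in the study of \emph{products of independent} random
matrices. Cook and Derrida \cite{CD} related the Lyapunov exponents of sparse
matrices to polymers with complex weights on trees; see also \cite{DES}. For
Gaussian matrices, rotation invariance, which underlies Newman's computation of
Lyapunov exponents \cite{Newman}, gives
\begin{equation}\label{eq:onestep}
 \bigl(|(Xv)_i|^2\bigr)_{i\le n}\overset{\mathrm{law}}{=}
 \Bigl(\xi_i\sum_jS_{ij}|v_j|^2\Bigr)_{i\le n}
 \qquad\text{for every deterministic }v\in\C^n .
\end{equation}
This suggests the matrix $\xi S$. However, eigenvectors and resolvents depend on
$X$, and \eqref{eq:onestep} fails for them. Our main observation is that for a
resolvent vector the failure is measured exactly by a ratio of two determinants. One
consequence is the identity
\begin{equation}\label{eq:identity}
 \E\frac1{\det(\Id-X)}=\Prob\bigl(\rho(\xi S)<1\bigr),
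\end{equation}
valid for every $n$ and every $S$. The change of variables behind it is of Kac--Rice
type, as in \cite{EKS}.

\subsection{The work of Han and Song on general profiles}

The most general earlier result is that of Han and Song \cite{HS}. They assume
\eqref{eq:standing} and $\max_{i,j}S_{ij}\to0$, and they allow a large class of entry
laws. They show that $\log|\det(z-X)|^2$ is within $o(n)$ of the logarithm of the
second moment, which is a permanent. This determines the whole limiting spectrum.

Their assumption on the variances excludes digraphs of bounded degree. We remove it,
at the price of treating only Gaussian entries and only the edge. Once it is removed,
the answer involves a quenched free energy, and Theorem~\ref{thm:lattice} shows that
this cannot be replaced by the annealed one. Like \cite{HS}, we use the row-by-row
concentration of the log-determinant.

\subsection{Extensions}

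We mention one immediate extension and two questions.
\begin{enumerate}
\item Diagonal disorder can be added. Let $A$ be diagonal and deterministic, with
entries at distance bounded below from $z$. Then $(z-A)^{-1}X$ has the law of our
model with profile $|z-A_{ii}|^{-2}S_{ij}$. Let $\Lambda^\pm(z)$ be the corresponding
free energies. By Lemmas~\ref{lem:potential} and~\ref{lem:flows} and
Theorem~\ref{thm:criterion}, the quantity
$\frac1n\log|\det(z-A-X)/\det(z-A)|$ tends to zero in probability if
$\Lambda^+(z)<0$. It is bounded below by a positive constant, with high probability,
if $\Lambda^-(z)>0$.
\item We do not know the edge for other entry laws. In particular, we do not know
whether the dichotomy of Theorem~\ref{thm:lattice} holds for random signs.
\item Our criterion compares the logarithmic potential of $\mu_X$ with a lower tail
of the polymer free energy. A sharper comparison might give the exponent with which
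the spectral mass vanishes at the edge when $m=1$.
\end{enumerate}

\subsection{Organization of the paper}

Section~\ref{sec:objects} introduces the two quantities that we compare: the
logarithmic potential of $X$ and the lower tail of $\rho(\xi S)$.
Section~\ref{sec:duality} proves the change of measure. Section~\ref{sec:criterion}
derives a criterion for the edge and proves Theorem~\ref{thm:main}, assuming an
estimate on a determinant that is established in Section~\ref{sec:loops}.
Section~\ref{sec:examples} treats regular digraphs and lattices.

\section{The logarithmic potential and the Perron root}\label{sec:objects}

For $t>0$, define
\begin{equation}\label{eq:uI}
 J(t)=\sum_{j=1}^n\log^+\frac{|\lambda_j|^2}{t},\qquad
 u_n(t)=\E J(t),\qquad
 I_n(t)=-\log\Prob\bigl(\rho(\xi S)<t\bigr).
\end{equation}
In this section we study $u_n$ and $I_n$ separately.

\subsubsection*{Concentration.}
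We use the following standard martingale estimate several times.

\begin{lemma}\label{lem:conc}
Let $F$ be an integrable function of independent variables $\omega_1,\dots,\omega_N$,
and let $\E_i$ denote integration over $\omega_i$. Suppose that for each $i$ there is
$F_i$, not depending on $\omega_i$, such that $\E_ie^{|F-F_i|/2}\le C_0$ almost
surely. Then, with $C$ depending only on $C_0$,
\begin{equation}\label{eq:mgf}
 \E e^{s(F-\E F)}\le e^{CNs^2}\qquad(|s|\le1/4).
\end{equation}
In particular, $\Prob(|F-\E F|\ge\eps N)\le2e^{-cN}$ with $c=c(\eps,C_0)>0$.
\end{lemma}

\begin{proof}
Jensen's inequality gives $|\E_iF-F_i|\le2\log C_0$, hence
$\E_ie^{|F-\E_iF|/2}\le C_0^2$. A Taylor expansion then gives
$\E_ie^{s(F-\E_iF)}\le e^{Cs^2}$ for $|s|\le1/4$. The $i$th martingale difference of
$F$ is the average of $F-\E_iF$ over $\omega_{i+1},\dots,\omega_N$. By convexity, it
satisfies the same bound conditionally on $\omega_1,\dots,\omega_{i-1}$. Multiplying
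these bounds proves \eqref{eq:mgf}.
\end{proof}

\subsubsection*{The logarithmic potential.}

\begin{lemma}\label{lem:potential}
Let $t>0$.
\begin{enumerate}
\item[(i)] We have $u_n(t)=\E\log|\det(\Id-t^{-1/2}X)|^2\le\kappa n/t$.
\item[(ii)] Both $\log|\det(\Id-t^{-1/2}X)|^2$ and $J(t)$ satisfy \eqref{eq:mgf} with
$N=n$ and a universal constant $C$.
\item[(iii)] Replacing some entries of $S$ by zero does not increase $u_n(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By scaling, take $t=1$. Jensen's formula gives
\begin{equation}\label{eq:jensen}
 J(1)=\frac1{2\pi}\int_0^{2\pi}\log|\det(\Id-e^{\mathrm i\theta}X)|^2\dd\theta ,
\end{equation}
and $e^{\mathrm i\theta}X$ has the law of $X$. This proves the identity in (i). The
$i$th row of $\Id-X$ has mean squared norm $1+\sum_jS_{ij}$, so the bound follows
from the inequalities of Hadamard and Jensen.

For (ii), condition on all the rows but one. The determinant then has the law of
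$\alpha+\beta g$, where $g$ is a standard complex Gaussian variable and
$(\alpha,\beta)\ne0$ almost surely. When $\max(|\alpha|,|\beta|)=1$, the moments
$\E|\alpha+\beta g|^{\pm1}$ are bounded by a universal constant. Thus
Lemma~\ref{lem:conc} applies with $F_i=2\log\max(|\alpha|,|\beta|)$. By convexity,
its hypothesis is preserved by the average \eqref{eq:jensen}.

For (iii), write $X=X'+X''$, where $X''$ holds the entries to be removed. The matrix
$X'+e^{\mathrm i\theta}X''$ has the law of $X$, and
$w\mapsto\log|\det(\Id-X'-wX'')|$ is subharmonic.
\end{proof}

\subsubsection*{The lower tail of the Perron root.}
The next lemma shows that the free energies \eqref{eq:Lambda} mark the point at which
$I_n(t)$ becomes of order $n$.

\begin{lemma}\label{lem:flows}
Let $t>0$.
\begin{enumerate}
\item[(i)] If $\log t<\Lambda^-$, then $\liminf I_n(t)/n>0$.
\item[(ii)] Let $\log t>\Lambda^+$ and $\delta>0$. For large $n$, with probability at
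least $1/2$, there is $a\in[0,\infty)^n$ such that $\sum_ia_i\le\delta n$ and
$\rho(e^{-a}\xi S)<t$.
\item[(iii)] If $\log t>\Lambda^+$, then $I_n(t)=o(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $\Phi_{\xi S}(f)=\Phi_S(f)+\sum_if_i\log\xi_i$. Hence $\Lambda_K(\xi S)$ is
either identically $-\infty$ or finite for all $\xi$. In the second case, replacing
$\xi_i$ by $1$ changes $\frac nK\Lambda_K(\xi S)$ by at most $|\log\xi_i|$. By
Lemma~\ref{lem:conc}, a deviation of $\Lambda_K(\xi S)$ from its mean by a fixed
amount has probability exponentially small in $n$. Since
$\Lambda_K(\xi S)\le\log\rho(\xi S)$ by \eqref{eq:DV}, this proves (i).

For (ii), choose $t'$ with $e^{\Lambda^+}<t'<t$ and put $W=\xi S/t'$. Let $T\ge0$ be
the maximum of $\Phi_W(f)$ over the flows, of any total mass, that satisfy $f_i\le1$
for all $i$. This is a concave program on the cone of flows supported by $W$, and
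$f=0$ satisfies the constraints strictly. There are therefore Lagrange multipliers
$a_i\ge0$ with
\[
 T=\sum_ia_i+\sup_{f\text{ flow}}\Bigl(\Phi_W(f)-\sum_ia_if_i\Bigr).
\]
By homogeneity the supremum is zero. Thus $\sum_ia_i=T$, and \eqref{eq:DV} gives
$\rho(e^{-a}W)\le1$.

It remains to bound $T$. Fix $K$, and let $w_i$ be the row sums of $W$. By Markov's
inequality and the concentration above, for large $n$ the event
\[
 \sum_iw_i\le4\kappa n/t',\qquad \Lambda_K(W)\le0
\]
has probability at least $1/2$. On this event, let $f\neq0$ be a flow with
$f_i\le1$. If $|f|\ge n/K$, then $\Phi_W(f)\le|f|\Lambda_K(W)\le0$. Otherwise, two
applications of Jensen's inequality give
\[
 \Phi_W(f)\le\sum_if_i\log w_i\le|f|\log\Bigl(1+\frac{\sum_iw_i}{|f|}\Bigr)
 \le\frac nK\log\Bigl(1+\frac{4\kappa K}{t'}\Bigr).
\]
This is at most $\delta n$ if $K$ is large.

For (iii), choose $\eps>0$ with $\log t-\eps>\Lambda^+$, and apply (ii) to
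$te^{-\eps}$. Round each $a_i$ down to a multiple of $\eps$. The rounded vector $a'$
satisfies $\rho(e^{-a'}\xi S)<t$, and it takes at most
$\binom{n+\lfloor\delta n/\eps\rfloor}{n}$ values. For each fixed $a'$, the density of
$e^{-a'}\xi$ is at most $e^{\delta n}$ times that of $\xi$. Consequently
\[
 \frac12\le\binom{n+\lfloor\delta n/\eps\rfloor}{n}e^{\delta n}e^{-I_n(t)}.
\]
We conclude by letting $n\to\infty$ and then $\delta\to0$.
\end{proof}

\subsubsection*{Short cycles.}
Let $S^{(M)}$ be obtained from $S$ by setting to zero every row whose sum exceeds
$M$. By \eqref{eq:standing}, there are at most $\kappa n/M$ such rows.

\begin{definition}[Local acyclicity]
The sequence $S_n$ is \emph{locally acyclic} if $\Tr\bigl[(S^{(M)})^k\bigr]=o(n)$ for
all fixed $k,M\ge1$.
\end{definition}

This condition concerns directed cycles only. It holds for the oriented tori of
Theorem~\ref{thm:lattice}.

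\begin{lemma}\label{lem:cycles}
If $u_n(t)=o(n)$ or $I_n(t)=o(n)$ for some $t>0$, then $S_n$ is locally acyclic.
\end{lemma}

\begin{proof}
Put $B=S^{(M)}$, and suppose that $\Tr B^k\ge cn$ along a subsequence. The closed
walks of length $k$ that use an edge with $B_{ij}\le\eps$ have total weight at most
\[
 k\eps\sum_{i,j}(B^{k-1})_{ji}\le k\eps M^{k-1}n .
\]
Fix $\eps$ so that this is at most $cn/2$, and call an edge heavy if $B_{ij}>\eps$.
Take a maximal family of vertex-disjoint cycles of length at most $k$ made of heavy
edges. Every closed walk of length $k$ with heavy edges meets this family. The closed
walks of length $k$ through a given vertex have total weight at most $kM^k$. Hence
the family contains at least $c'n$ cycles, for some $c'>0$.

By Lemma~\ref{lem:potential}(iii), $u_n(t)$ is at least the sum over these cycles of
$\E\log^+\prod(|X_{ij}|^2/t)$, the product being over the edges of the cycle. Each
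term is bounded below by a positive constant. Likewise, $\rho(\xi S)<t$ forces
$\prod(\xi_iS_{ij}/t)<1$ on each cycle. These events are independent, and their
probabilities are bounded away from one. So neither $u_n(t)$ nor $I_n(t)$ is $o(n)$.
\end{proof}

\section{The resolvent and the polymer}\label{sec:duality}

In this section $n$ and $S$ are fixed. We work at $t=1$ and write
\[
 \Omega=\{\eta\in(0,\infty)^n:\rho(\eta S)<1\},\qquad p=\Prob(\xi\in\Omega),\qquad
 D=\det(\Id-X).
\]
The set $\Omega$ is stable under decreasing a coordinate. For $\eta\in\Omega$, put
\begin{equation}\label{eq:Delta}
 \Delta=\Delta(\eta)=\det(\Id-\eta S)
 =\exp\Bigl(-\sum_{k\ge1}\frac{\Tr[(\eta S)^k]}k\Bigr)\in(0,1].
\end{equation}

To a vector $v\in(\C\setminus\{0\})^n$ we attach
\begin{equation}\label{eq:eta}
 x_i=|v_i|^2,\qquad \sigma_i^2=1+\sum_jS_{ij}x_j,\qquad
 \eta_i=\frac{x_i}{\sigma_i^2},\qquad P_{ij}=\frac{S_{ij}x_j}{\sigma_i^2}.
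\end{equation}
The row sums of $P$ are $1-\sigma_i^{-2}<1$. Since $P_{ij}=\eta_iS_{ij}x_j/x_i$, the
matrix $P$ is similar to $\eta S$. Hence $\eta\in\Omega$ and
$\det(\Id-P)=\Delta(\eta)$. The map $x\mapsto\eta$ is a diffeomorphism from
$(0,\infty)^n$ onto $\Omega$, with inverse
\begin{equation}\label{eq:x}
 x=\sum_{k\ge0}(\eta S)^k\eta .
\end{equation}
Thus $x_i$ is the partition function of the walks from $i$ in the environment $\eta$.

We now define two laws for the pair $(X,v)$. Let $b\in\C^n$ be a standard complex
Gaussian vector independent of $X$. For a deterministic $v$, let $\Prob_v$ be the law
of $X$ conditioned on the linear constraint $Xv+b=v$.
\begin{itemize}
\item Under $\Prob$, the matrix $X$ has its original law and $v=(\Id-X)^{-1}b$.
\item Under $\Q$, the vector $\eta$ has the law of $\xi$ conditioned on $\Omega$. The
moduli of the $v_i$ are given by \eqref{eq:x}, and their phases are independent and
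uniform. Given $v$, the matrix $X$ has law $\Prob_v$.
\end{itemize}
The corresponding expectations are denoted by $\E_v$, $\E$ and $\E_\Q$.

\begin{proposition}[Change of measure]\label{prop:duality}
The laws $\Prob$ and $\Q$ are equivalent, and
\begin{equation}\label{eq:RN}
 \frac{\mathrm d\Prob}{\mathrm d\Q}=p\,\frac{|D|^2}{\Delta(\eta)}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\nu$ be the original law of $X$, and let $\varphi$ be the density of $b$. The
real Jacobian of $v\mapsto(\Id-X)v$ is $|D|^2$. So the law of $(X,v)$ under $\Prob$ is
\[
 |D|^2\,\varphi(v-Xv)\,\nu(\mathrm dX)\dd v .
\]
For fixed $v$, the coordinates of $Xv+b$ are independent centered complex Gaussian
variables with variances $\sigma_i^2$. By Bayes' formula,
\[
 \varphi(v-Xv)\,\nu(\mathrm dX)=\psi(v)\,\Prob_v(\mathrm dX),\qquad
 \psi(v)=\prod_i\frac{e^{-\eta_i}}{\pi\sigma_i^2}.
\]
Write $v_i=\sqrt{x_i}\,e^{\mathrm i\theta_i}$. From \eqref{eq:eta} we get
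$\partial\log\eta_i/\partial\log x_j=\delta_{ij}-P_{ij}$, and this matrix has
determinant $\Delta(\eta)$. Therefore
\[
 \psi(v)\dd v=\prod_i\eta_ie^{-\eta_i}\dd(\log x_i)\frac{\mathrm d\theta_i}{2\pi}
 =\frac{\mathbf1_\Omega(\eta)}{\Delta(\eta)}
   \prod_ie^{-\eta_i}\dd\eta_i\frac{\mathrm d\theta_i}{2\pi}.
\]
This is \eqref{eq:RN}. The density is positive $\Q$-almost surely because each
$\Prob_v$ is absolutely continuous with respect to $\nu$.
\end{proof}

The two determinants in \eqref{eq:RN} are closely related.

\begin{lemma}\label{lem:conditional}
For every $v\in(\C\setminus\{0\})^n$,
\[
 \E_vD=\Delta,\qquad \E_v\log|D|\ge\log\Delta,\qquad
 \E_v|D|^2\le\Delta\prod_i\max(1,\eta_i^{-1}).
\]
\end{lemma}

\begin{proof}
Put $Y_{ij}=X_{ij}v_j/v_i$, so that $D=\det(\Id-Y)$. Before conditioning, the
variables $Y_{i1},\dots,Y_{in}$ and $b_i/v_i$ are independent, with variances
$P_{ij}/\eta_i$ and $\sigma_i^{-2}/\eta_i$. The constraint says that their sum is
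one. Under $\Prob_v$, the rows of $Y$ are therefore independent complex Gaussian
vectors with
\[
 \E_vY_{ij}=P_{ij},\qquad
 \E_v\bigl[(Y_{ij}-P_{ij})\overline{(Y_{ik}-P_{ik})}\bigr]
 =\eta_i^{-1}(P_{ij}\delta_{jk}-P_{ij}P_{ik}),
\]
and the law of $Y-P$ is invariant under multiplication by a phase. The first two
claims follow from the mean value property of the polynomial
$w\mapsto\det(\Id-P-w(Y-P))$ and the subharmonicity of the logarithm of its modulus.

For the third, we use the random-mapping form of the matrix-tree theorem. Let $H$
have independent rows, the $i$th being $e_j$ with probability $P_{ij}$ and zero with
probability $\sigma_i^{-2}$. If the digraph of $H$ has no cycle, then $H$ is
nilpotent; otherwise $1$ is an eigenvalue. Hence $\det(\Id-H)\in\{0,1\}$, and
\[
 \E|\det(\Id-H)|^2=\E\det(\Id-H)=\det(\Id-P)=\Delta .
\]
The row $H_i$ has mean $P_i$ and covariance $P_{ij}\delta_{jk}-P_{ij}P_{ik}$. For every
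complex affine function $\ell$, it follows that
\[
 \E_v|\ell(Y_i)|^2=|\ell(P_i)|^2+\eta_i^{-1}\operatorname{Var}\ell(H_i)
 \le\max(1,\eta_i^{-1})\,\E|\ell(H_i)|^2 .
\]
The determinant is affine in each row, so we can replace the rows of $Y$ by those of
$H$ one at a time.
\end{proof}

For $U\subseteq[n]$, let $\Delta_U$ be the principal minor of $\Id-\eta S$ indexed by
$U$, with $\Delta_\varnothing=1$. These minors are positive on $\Omega$.

\begin{lemma}\label{lem:minors}
Let $\eta$ be a random point of $\Omega$ whose density on $(0,\infty)^n$ is
nonincreasing in each coordinate. For $0<s<1$ and $U\subseteq[n]$, the expectation of
$(\Delta_U/\Delta)^s$ is at most $(1-s)^{-(n-|U|)}$.
\end{lemma}

\begin{proof}
Let $i\notin U$. Schur's formula gives $\Delta_{U\cup\{i\}}=\Delta_U(1-\eta_iR)$,
where
\[
 R=S_{ii}+S_{iU}\bigl(\Id-(\eta S)_{UU}\bigr)^{-1}(\eta S)_{Ui}\ge0
\]
depends only on $\eta_U$. Given $\eta_U$, the variable $\eta_i$ has a nonincreasing
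density, and $\eta_iR<1$. So $\eta_iR$ is stochastically dominated by a uniform
variable on $[0,1]$, and the conditional expectation of $(1-\eta_iR)^{-s}$ is at most
$(1-s)^{-1}$. Now add the vertices outside $U$ one at a time.
\end{proof}

\begin{corollary}\label{cor:apriori}
Under $\Prob$ we have $\E\bigl[|D|^{-1}\Delta^{-1/4}\bigr]\le12^n$. Moreover,
\eqref{eq:identity} holds.
\end{corollary}

\begin{proof}
By \eqref{eq:RN}, Lemma~\ref{lem:conditional} and the Cauchy--Schwarz inequality,
\[
 \E\bigl[|D|^{-1}\Delta^{-1/4}\bigr]=p\,\E_\Q\bigl[|D|\,\Delta^{-5/4}\bigr]
 \le\int_\Omega\Delta^{-3/4}\prod_i\max(1,\eta_i^{-1/2})e^{-\eta_i}\dd\eta .
\]
The weight $\mathbf1_\Omega\prod_i\max(1,\eta_i^{-1/2})e^{-\eta_i}$ is nonincreasing
in each coordinate and has total mass at most $3^n$. Lemma~\ref{lem:minors} with
$U=\varnothing$ bounds the integral by $3^n4^n$. Since $\Delta\le1$, the variable
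$D^{-1}$ is integrable, and $\E D^{-1}=p\,\E_\Q[\overline D/\Delta]=p$.
\end{proof}

\section{The edge criterion}\label{sec:criterion}

We can now compare the two quantities in \eqref{eq:uI}.

\begin{theorem}[Edge criterion]\label{thm:criterion}
Assume \eqref{eq:standing}. For every $t>0$,
\[
 u_n(t)=o(n)\quad\Longleftrightarrow\quad I_n(t)=o(n).
\]
\end{theorem}

The density \eqref{eq:RN} has three factors, and the criterion concerns two of them.
The next proposition disposes of the third.

\begin{proposition}\label{prop:loops}
Assume \eqref{eq:standing}, and suppose that $S_n$ is locally acyclic. Then
$\E_\Q\Delta^{-s}=e^{o(n)}$ for every $0<s<1$.
\end{proposition}

Here is the idea. By \eqref{eq:Delta}, $\log(1/\Delta)$ is a sum over closed walks,
and local acyclicity controls the short ones. The long ones are more delicate: when
$\Omega$ is unlikely, conditioning on it can leave $\rho(\eta S)$ extremely close to
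one. We remove the long walks by deleting a small random fraction of the vertices. By
Lemma~\ref{lem:minors}, putting a vertex back costs only a constant factor, however
small $p$ may be. The details are in Section~\ref{sec:loops}.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Replacing $S$ by $S/t$, we take $t=1$. Then $u_n:=u_n(1)=\E\log|D|^2$ and
$I_n:=I_n(1)=-\log p$. By Lemma~\ref{lem:cycles}, either of the two conditions
implies local acyclicity, so Proposition~\ref{prop:loops} is available in both
directions.

Suppose first that $I_n=o(n)$. Since $\Delta\le1$, formula \eqref{eq:RN} gives
$\E_\Q|D|^2\le1/p$. Together with Jensen's inequality and
Lemma~\ref{lem:conditional}, this yields
\begin{equation}\label{eq:twosided}
 2\,\E_\Q\log\Delta\le\E_\Q\log|D|^2\le I_n .
\end{equation}
Proposition~\ref{prop:loops} and Jensen's inequality give
$\E_\Q\log(1/\Delta)=o(n)$. The relative entropy of $\Q$ with respect to $\Prob$ thus
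satisfies
\[
 \operatorname{Ent}(\Q\,|\,\Prob)=I_n+\E_\Q\log\Delta-\E_\Q\log|D|^2
 \le I_n+\E_\Q\log(1/\Delta)=o(n).
\]
Apply the entropy inequality
$\E_\Q G\le\operatorname{Ent}(\Q\,|\,\Prob)+\log\E e^G$ to $G=s(u_n-\log|D|^2)$, with
$0<s\le1/4$. By Lemma~\ref{lem:potential}(ii) and \eqref{eq:twosided},
\[
 u_n\le I_n+s^{-1}\operatorname{Ent}(\Q\,|\,\Prob)+Csn .
\]
Letting $n\to\infty$ and then $s\to0$ shows that $u_n=o(n)$.

Conversely, suppose that $u_n=o(n)$, and fix $\eps,s\in(0,1)$. By
Lemma~\ref{lem:potential}(ii), $|D|^2\le e^{\eps n}$ with probability tending to one.
Corollary~\ref{cor:apriori} and Markov's inequality give
\[
 \Prob\bigl(|D|^2\le e^{\eps n},\ \Delta<e^{-16n}\bigr)\le e^{n/2}e^{-4n}12^n
 \longrightarrow0 .
\]
For large $n$, the event $\mathcal A=\{|D|^2\le e^{\eps n},\ \Delta\ge e^{-16n}\}$
therefore has probability at least $1/2$. By \eqref{eq:RN},
\[
 \frac12\le p\,\E_\Q\Bigl[\frac{|D|^2}{\Delta}\mathbf1_{\mathcal A}\Bigr]
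 \le e^{-I_n}\,e^{\eps n}\,e^{16(1-s)n}\,\E_\Q\Delta^{-s}.
\]
Proposition~\ref{prop:loops} gives $\limsup I_n/n\le\eps+16(1-s)$. Let $\eps\to0$ and
$s\to1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (a), put $t=r^2$. By Lemma~\ref{lem:flows}(i), there is no subsequence along
which $I_n(t)=o(n)$. By Theorem~\ref{thm:criterion}, the same is true of $u_n(t)$.
Hence $u_n(t)\ge3c_0n$ for some $c_0>0$ and all large $n$. Choose $t'>t$ with
$\kappa/t'\le c_0$. By Lemma~\ref{lem:potential}(i) and (ii), with probability tending
to one,
\[
 c_0n\le J(t)-J(t')\le\#\{j:|\lambda_j|>r\}\,\log(t'/t).
\]

For (b), choose $t$ with $e^{\Lambda^+}<t<r^2$. Lemma~\ref{lem:flows}(iii) and
Theorem~\ref{thm:criterion} give $u_n(t)=o(n)$. The expected number of eigenvalues of
modulus larger than $r$ is at most $u_n(t)/\log(r^2/t)$.

Suppose now that $\mu_X\to\mu$. Part (b) gives the inequality $\le$ in
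\eqref{eq:outer}. If $0<r<e^{\Lambda^+/2}$, then for some $K$ the numbers
$\E\Lambda_K(\xi S)$ stay above a constant larger than $\log r^2$ along a
subsequence. Part (a) applied to this subsequence gives $\mu(\{|z|\ge r\})>0$.
\end{proof}

\section{Proof of the estimate on the determinant
\texorpdfstring{$\Delta$}{Delta}}\label{sec:loops}

We prove Proposition~\ref{prop:loops}. Fix $s<s'<1$ and $0<\delta<1$, and put
\[
 \widetilde\Delta=\det\bigl(\Id-(1-\delta)\eta S\bigr).
\]
We estimate separately the two factors in
$\Delta^{-1}=(\widetilde\Delta/\Delta)\,\widetilde\Delta^{-1}$.

\medskip
\paragraph{Step 1: long walks.}
The determinant is affine in each $\eta_i$, and setting $\eta_i=0$ deletes the vertex
$i$. Hence
\[
 \widetilde\Delta=\sum_{U\subseteq[n]}(1-\delta)^{|U|}\delta^{n-|U|}\Delta_U .
\]
Under $\Q$, the density of $\eta$ is nonincreasing in each coordinate. Using the
subadditivity of $y\mapsto y^{s'}$ and then Lemma~\ref{lem:minors}, we obtain
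\begin{equation}\label{eq:long}
 \E_\Q\bigl(\widetilde\Delta/\Delta\bigr)^{s'}
 \le\Bigl((1-\delta)^{s'}+\frac{\delta^{s'}}{1-s'}\Bigr)^n
 \le\exp\Bigl(\frac{\delta^{s'}n}{1-s'}\Bigr).
\end{equation}

\medskip
\paragraph{Step 2: short walks.}
Fix $M\ge1$. Call a vertex $i$ exceptional if $\eta_i>M$ or $\sum_jS_{ij}>M$. There
are at most $N_M+\kappa n/M$ exceptional vertices, where $N_M=\#\{i:\eta_i>M\}$.

On $\Omega$, each diagonal entry of $(\eta S)^k$ is at most $\rho(\eta S)^k\le1$.
Thus $\Tr[(\eta S)^k]\le n$, and the closed walks of length $k$ through a given vertex
contribute at most $k$ to this trace. Separating the walks that avoid all exceptional
vertices, we get
\[
 \Tr[(\eta S)^k]\le\min\Bigl(n,\,M^k\Tr\bigl[(S^{(M)})^k\bigr]\Bigr)
 +k\Bigl(N_M+\frac{\kappa n}M\Bigr).
\]
Multiply by $(1-\delta)^k/k$ and sum over $k$. Local acyclicity and dominated
convergence give
\[
 \log(1/\widetilde\Delta)\le o(n)+\frac1\delta\Bigl(N_M+\frac{\kappa n}M\Bigr),
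\]
where the term $o(n)$ is deterministic. The variable $N_M$ is increasing in $\eta$,
and the event $\Omega$ is decreasing. By the Harris inequality for product measures,
for every $a>0$,
\[
 \E_\Q e^{aN_M}\le\bigl(1+e^{a-M}\bigr)^n .
\]
For every $q>0$, it follows that
\[
 \limsup_{n\to\infty}\frac1n\log\E_\Q\widetilde\Delta^{-q}
 \le\frac{q\kappa}{\delta M}+e^{q/\delta-M}.
\]
Letting $M\to\infty$, we conclude that
\begin{equation}\label{eq:short}
 \E_\Q\widetilde\Delta^{-q}=e^{o(n)}\qquad\text{for every }q>0 .
\end{equation}

\medskip
H\"older's inequality, with \eqref{eq:long} and \eqref{eq:short} for $q=ss'/(s'-s)$,
now gives
\[
 0\le\limsup_{n\to\infty}\frac1n\log\E_\Q\Delta^{-s}\le\frac{\delta^{s'}}{1-s'} .
\]
Since $\delta$ is arbitrary, the proposition follows. \qed

\section{Regular digraphs and lattices}\label{sec:examples}

\subsection{Proof of Corollary~\ref{cor:regular}}

For (i), the flow $f=S/(nd)$ has $f_i=1/n$, and
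\[
 \E\Phi_{\xi S}(f)=\log d+\E\log\xi_1=\log d-\gamma .
\]

For (ii), let $t>d$ and let $c_k\le nd^k$ be the number of directed cycles of length
$k$. Expand $\det(\Id-t^{-1/2}X)$ over families of disjoint cycles. Distinct families
give orthogonal terms, so
\[
 u_n(t)\le\log\E|\det(\Id-t^{-1/2}X)|^2\le\sum_{k\ge1}c_kt^{-k}=o(n),
\]
by dominated convergence. Theorem~\ref{thm:criterion} gives $I_n(t)=o(n)$.
Lemma~\ref{lem:flows}(i), applied to subsequences, then gives $\Lambda^+\le\log t$.

For (iii), it remains to show that $\Lambda^-\ge\log d$. Suppose not. Since
$\Lambda_K$ increases with $K$, a diagonal extraction gives a subsequence along which
$\Lambda^+<\log d$. Along it, choose $t$ and $\eps>0$ with
$e^{\Lambda^+}<t<de^{-\eps}$, and let $0<\delta\le1$. By Lemma~\ref{lem:flows}(ii),
with probability at least $1/2$ there are vectors $a\ge0$ and $x>0$ such that
\begin{equation}\label{eq:super}
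 \sum_ia_i\le\delta n,\qquad e^{-a_i}\xi_i\sum_jS_{ij}x_j\le tx_i\quad\text{for all }i .
\end{equation}
We work on this event, intersected with finitely many events of probability tending
to one.

On every edge $i\to j$, we have $\log x_j-\log x_i\le a_i+\log^+(t/\xi_i)$. By
regularity the left sides sum to zero, so their absolute values sum to at most $Cn$.
Normalize $x$ to have median one. Edge expansion, applied to the level sets of
$\log x$, gives $\sum_i|\log x_i|\le C'n$. The set $B=\{i:|\log x_i|>M\}$ thus has at
most $C'n/M$ elements, where $C'$ does not depend on $\delta$.

For fixed $k$, let $V=(\xi S/d)^k$. On the limiting tree, a column sum of $V$ is the
$k$th term of Mandelbrot's martingale. A row sum is the $(k-1)$th term times an
independent exponential variable. By the theorem of Kahane and Peyri\`ere \cite{KP},
this martingale is uniformly integrable when $\E[\xi_1\log\xi_1]<\log d$. This holds
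here, because $\E[\xi_1\log\xi_1]=1-\gamma<\log2$. By the law of large numbers for
local functions of $\xi$, we can therefore fix $M$, independently of $k$ and $\delta$,
so that
\begin{equation}\label{eq:mass}
 \sum_{i,j\notin B}V_{ij}\ge n/2 .
\end{equation}

We now bound this sum from above. Let $B'=\{i:a_i>\eps\}$, so that
$|B'|\le\delta n/\eps$. By iterating \eqref{eq:super}, the walks that avoid $B'$
contribute at most $ne^{2M}(e^\eps t/d)^k$. At most $(k+1)d^k|B'|$ walks meet $B'$.
By the Cauchy--Schwarz inequality, they contribute at most $C_kn\sqrt{\delta/\eps}$.
Choosing $k$ large and then $\delta$ small contradicts \eqref{eq:mass}. \qed

\subsection{Proof of Theorem~\ref{thm:lattice}}

Let $Z_k(y)$ be the part of $Z_k$ that comes from the paths ending at $(k,y)$. We
consider only endpoints that can be reached. Setting the weights of one time slice to
one changes $\log Z_k$, or $\log Z_k(y)$, by $\log\sum_i\pi_i\xi_i$, where $\pi$ is a
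probability vector determined by the other slices. By Jensen's inequality, both
moments $\E(\sum_i\pi_i\xi_i)^{\pm1/2}$ are at most $\sqrt\pi$. So
Lemma~\ref{lem:conc} applies to these logarithms with $N=k$. There are at most
$(2k+1)^m$ endpoints, and \eqref{eq:mgf} gives
\begin{equation}\label{eq:p2p}
 \max_y\E\log Z_k(y)=\E\log Z_k+o(k)=kF_m+o(k).
\end{equation}

\medskip
\paragraph{Step 1: the lower bound.}
Fix $k$ and $y$, let $L>2k$, and put $W=\xi S$. For each vertex $o$ of the torus,
choose a path of length $k$ from $o$ to $o+(k,y)$ with probability proportional to
its $W$-weight. Let $f^o_{ij}$ be the probability that it uses the edge $i\to j$. For
a vertex $i$ on such a path, let $h(i)$ be the total weight of the continuations from
$i$ to the endpoint. Then $f^o_{ij}/f^o_i=W_{ij}h(j)/h(i)$, and the sum defining
$\Phi_W(f^o)$ telescopes:
\[
 \Phi_W(f^o)=\log h(o)\overset{\mathrm{law}}{=}\log Z_k(y).
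\]
Translation by $(k,y)$ is a bijection of the torus, so $f=\frac1{nk}\sum_of^o$ is a
flow. It satisfies $|f|=1$ and $f_i\le d^k/n$. By concavity and homogeneity,
$\E\Phi_W(f)\ge\frac1k\E\log Z_k(y)$. With \eqref{eq:p2p}, this gives
$\Lambda^-\ge F_m$. By Theorem~\ref{thm:main}(a), for every $r<e^{F_m/2}$ and every
$j=o(n)$ we have $|\lambda_j|>r$ with probability tending to one.

\medskip
\paragraph{Step 2: the upper bound.}
Let $k=\lfloor L/3\rfloor$. When we compute $X^ke_j$ by successive multiplications,
each step uses the rows of a new time slice. So \eqref{eq:onestep} applies at each
step, and $|(X^k)_{ij}|^2$ is either zero or distributed as some $Z_k(y)\le Z_k$. By
Lemma~\ref{lem:conc} and a union bound over the $L^{2m+2}$ entries, for every
$\eps>0$,
\[
 |\lambda_1|^{2k}\le\sum_{i,j}|(X^k)_{ij}|^2\le L^{2m+2}e^{k(F_m+\eps)}
\]
with probability tending to one. This completes the proof of the convergence.

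\medskip
\paragraph{Step 3: the role of the dimension.}
Let $m\ge3$. We use the second moment argument of \cite{Bolt}. The ratio
$\E Z_k^2/(\E Z_k)^2$ equals $\E2^{\mathcal N}$, where $\mathcal N$ counts the times
in $\{0,\dots,k-1\}$ at which two independent simple random walks from the origin
coincide. After each meeting, the chance of another is the return probability of the
simple random walk on $\Z^m$, which is at most $0.341<1/2$. So the ratio is bounded.
By the Paley--Zygmund inequality, $Z_k\ge d^k/2$ with probability bounded below. The
concentration of $\log Z_k$ then gives $F_m=\log d$.

Let $m\le2$. We use the theorems of Comets and Vargas \cite{CV} for $m=1$ and of
Lacoin \cite{Lacoin} for $m=2$. They state that the free energy is strictly smaller
than $\log(2m)$ whenever the vertex weights are independent, identically distributed,
nonconstant, of mean one, and bounded away from $0$ and $\infty$. Apply this to the
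two-valued weights $\xi'_i=\E[\xi_i\mid\mathbf1_{\{\xi_i>1\}}]$. Their partition
function $Z'_k$ is a conditional expectation of $Z_k$, so
$\E\log Z_k\le\E\log Z'_k$. Hence $F_m<\log d$. \qed

\end{document}
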